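\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{parskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\qedsymbol}{$\blacktriangle$}

\newcommand{\Pbb}{\mathbb{P}}
\newcommand{\Sbb}{\mathbb{S}}
\newcommand{\Tbb}{\mathbb{T}}
\newcommand{\Mbb}{\mathbb{M}}
\newcommand{\Ebb}{\mathbb{E}}
\newcommand{\Rbb}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\on}{\upharpoonright}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\rge}{\operatorname{rge}}
\newcommand{\Ev}{\operatorname{Ev}}

\title[Free systems and $\aleph_2$-dense sets of reals]{Forcing with countable working parts and free systems as side conditions, and isomorphisms of $\aleph_2$-dense sets of reals}
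\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We describe a way of adding $\aleph_3$ many objects of size $\omega_2$, each responding to those before it, by conditions with countable working parts. The side conditions include arbitrary `free systems' of constraints, a class which is closed under taking the trace on a submodel. Starting from a measurable cardinal, we use such a forcing to prove that the principle $(**)$ of Moore and Todorcevic is consistent with CH. A further ccc forcing gives a model of Martin's axiom in which any two $\aleph_2$-dense sets of reals are order isomorphic. This answers a question asked by Baumgartner in 1973.
\end{abstract}

\maketitle

\section*{Introduction}
\setcounter{section}{1}

An uncountable object can often be added by conditions much smaller than itself. Such a condition has a working part, which is a fragment of the object, and side conditions, which restrict how the fragment may grow so that cardinals are not collapsed. Todorcevic's use of elementary submodels as side conditions (\cite{Todorcevic}) made this a general method for objects of size $\omega_1$. Mitchell (\cite{Mitchell}) developed a version for $\omega_2$. Morgan (\cite{Morgan}) showed that the models in a Mitchell-style condition can be arranged in the pattern of a simplified morass, and Neeman (\cite{Neeman}) worked with models of two sizes.

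It is much harder to add a long sequence of objects of size $\omega_2$ when each must respond to the earlier ones. A well-known test problem comes from the real line. A set of reals is \emph{$\lambda$-dense} if it meets every nonempty open interval in exactly $\lambda$ points. Cantor showed that any two $\aleph_0$-dense sets are order isomorphic. Baumgartner (\cite{Baumgartner}) proved the corresponding statement for $\aleph_1$ consistent, and asked about $\aleph_2$. The methods of his proof were extended in many directions in \cite{ARS}.

Moore and Todorcevic (\cite{MT}) showed that consistently there are two $\aleph_2$-dense sets which are not isomorphic in any outer model with the same $\aleph_2$. They also reduced a positive answer to the following principle, whose consistency they left open.

\begin{quote}
$(**)$ Given at most $\aleph_2$ injections $f:\omega_2\to\omega_2$, there is an injection $g:\omega_2\to\omega_2$ such that for each given $f$ there is a countable set outside which $f(a)\ne g(a)$ for all $a$, and $f(g(a))\ne g(a')$ for all $a\ne a'$.
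\end{quote}

Krueger (\cite{Krueger}) has recently studied related combinatorial properties. Neeman has announced, in lectures, a proof from large cardinals that the isomorphism statement for $\aleph_2$ is consistent. We know of no written account of that proof, and nothing here depends on it.

We show that, given a measurable cardinal, a countably closed forcing produces a model of CH and a strong form of $(**)$. It follows that Baumgartner's question has a positive answer.

The obvious conditions for adding $g$ are countable pieces of it, together with promises concerning countably many $f$. To see that $\omega_2$ survives, one takes a condition $p$ and a model $N$, and looks in $N$ for a member of a given dense set which respects the promises of $p$. These promises need not belong to $N$, and in an iteration they mention names. Before a new value of $g$ is allowed, the names must be evaluated by extending earlier coordinates. That creates further values and further promises, both inside and outside $N$. So the constraint which $p$ places on $N$ is far more complicated than a promise of the original kind.

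Our response is to admit all such constraints as side conditions. A \emph{system} is a countably closed order which follows the growth of the working part. It is \emph{free} if it can always be made ready to accept almost any new value at a given coordinate, by moves at earlier coordinates made jointly with any other free system. This is a definition by recursion on coordinates. The trace of a free system on a model is again free. Reflection then finds the required member of $N$.

Several ingredients are familiar. Reflection at a large cardinal was used to control countable conditions by Laver and Shelah (\cite{LS}). Side conditions which act on many coordinates at once appear in \cite{Mitchell}. The hereditarily large sets of Section \ref{kappa} are like those of Radin forcing (\cite{Radin}). The ccc argument in Section \ref{reals} is a variant of those in \cite{Baumgartner} and \cite{MT}, and is included so that the paper is self-contained.

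\begin{notation}
Countable includes finite. Stronger conditions are smaller. Until the end of Section \ref{evade}, $\kappa$ is a measurable cardinal and $2^\kappa=\kappa^+$. We write $\chi$ for a sufficiently large regular cardinal. For each $\xi<\kappa^+$ we fix a surjection $e_\xi:\kappa\to\xi+1$.
\end{notation}

Here is the principle we shall force.

\begin{definition}\label{ev}
An \emph{operator} on $\lambda$ is a function $\Phi$ from finite subsets of $\lambda$ to countable subsets of $\lambda$. A function $g:\lambda\to\lambda$ \emph{evades} $\Phi$ if there is a countable $E\subseteq\lambda$ such that every finite subset of $\lambda\setminus E$ has an enumeration $a_1,\dots,a_n$ with
\[
g(a_k)\notin\Phi(\{a_1,\dots,a_k,g(a_1),\dots,g(a_{k-1})\})\qquad(1\le k\le n).
\]
$\Ev(\lambda)$ is the statement that for every family of at most $\aleph_2$ operators on $\lambda$ there is an injection $g:\lambda\to\lambda$ which evades all of them.
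\end{definition}

Sections \ref{background} and \ref{operations} develop free systems, and Section \ref{main} defines the forcing. Sections \ref{cc} and \ref{kappa} show that it preserves $\omega_1$ and the cardinals from $\kappa$ upwards, and makes $\kappa$ into $\omega_2$. Section \ref{evade} shows that it forces $\Ev(\omega_2)$. Section \ref{reals} deals with sets of reals, and the results are collected in Section \ref{summary}.

\section{Background material on positions and free systems.}\label{background}

We shall add one function for each ordinal below $\kappa^+$. Ordinals used in this way are called \emph{tags}.

\begin{definition}
A \emph{box} is a pair $K=(W,\gamma)$ such that $\gamma\le\kappa$ is inaccessible, $W\subseteq\kappa^+$, $|W|\le\gamma$, and $W\cap(\xi+1)=e_\xi[\gamma]$ for all $\xi\in W$. We call $\gamma$ its \emph{height} and the members of $W\cup\{\infty\}$ its \emph{indices}.

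We write $(Z,c)\subseteq(W,\gamma)$ if $Z\subseteq W$ and $c\le\gamma$. We let $K^\xi=(W\cap\xi,\gamma)$. The \emph{top boxes} are $L^\alpha=(\alpha,\kappa)$ for $\alpha<\kappa^+$.
\end{definition}

If $J=(Z,c)$ and $K=(W,\gamma)$ are boxes with $c\le\gamma$, then $Z\cap W$ is an initial segment of $Z$. Indeed, if $\xi\in Z\cap W$ then $Z\cap(\xi+1)=e_\xi[c]\subseteq W$. So $J\cap K=(Z\cap W,c)$ is a box. This is the pattern made by the ranges of the maps in a simplified morass.

For each box $K=(W,\gamma)$ fix a continuous increasing sequence $\langle W_b\mid b<\gamma\rangle$ of sets of size less than $\gamma$ with union $W$. Put $K_b=(W_b,b)$. This is a box for all inaccessible $b$ in a club of $\gamma$. Any two such sequences agree on a club.

\begin{definition}
A \emph{position} on $K=(W,\gamma)$ is a function $y$ with $\dom(y)\subseteq W\times\gamma$ such that
\begin{itemize}
\item $y(\xi,h)<h$ for all $(\xi,h)\in\dom(y)$, and only countably many values are nonzero;
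\item $\dom(y)$ is a union of countably many sets, each of which is either $Z\times\{c\}$ for a box $(Z,c)\subseteq K$ with $c<\gamma$, or a singleton $\{(\xi,h)\}$ with $h$ not inaccessible.
\end{itemize}
A member $(\xi,h)$ of $\dom(y)$ is an \emph{entry}, with tag $\xi$ and height $h$. An entry of inaccessible height with value $a\ne0$ is a \emph{point} with \emph{label} $a$. For a box $J=(Z,c)\subseteq K$ we write $y\on J$ for the restriction of $y$ to $Z\times c$. It is a position on $J$.
\end{definition}

A point $(\xi,b)$ with label $a$ offers $b$ as a value at $a$ for the $\xi$th function. Entries at heights which are not inaccessible serve only to collapse cardinals. The sets $Z\times\{c\}$ are side conditions, and say that the forcing inside $(Z,c)$ must be allowed to continue.

\begin{definition}
Let $y$ be a position on $K=(W,\gamma)$. A box $J=(Z,c)\subseteq K$ is \emph{open} in $y$ if $c=\gamma$ or $Z\times\{c\}\subseteq\dom(y)$.

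A \emph{request} in $y$ is a pair $(J,a)$, where $J=(Z,c)$ is open in $y$, $a<c$, and either $a=0$ or $Z$ has a largest element. If $a\ne0$, that element is the \emph{tag} of the request.

Suppose $a<b<c$, $J_b$ is a box containing the tag of the request if there is one, and $y$ has no entries of height $b$. Then $y+(J,a,b)$ is the position obtained by adding the entries $Z_b\times\{b\}$ to $y$. All receive the value $0$, except that if the request has tag $\xi$ then $(\xi,b)$ receives the value $a$.
\end{definition}

\begin{definition}
A \emph{staircase} on $(W,\gamma)$ is a continuous increasing sequence $\Delta=\langle\Delta_h\mid h<\gamma\rangle$ of subsets of $W$ with $|\Delta_h|\le|h|+\aleph_0$. An entry $(\xi,h)$ is \emph{under} $\Delta$ if $h$ is inaccessible and $\xi\in\Delta_h$.
\end{definition}

A countable pointwise union of staircases is a staircase.

\begin{definition}
A \emph{system} $\Sbb$ on a box $K$ is a set of \emph{states}, with a preorder $\le_\xi$ for each index $\xi$ of $K$, and with a position $y(s)$ and a staircase $\Delta(s)$ on $K$ for each state $s$, satisfying (S1)--(S3) below.

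We write $\le$ for $\le_\infty$. A state $s$ \emph{reaches} $y$ if $y=y(t)$ for some $t\le s$. It \emph{admits} $y$ if there is a state $t$ such that $y(t)=y$, $\Delta(t)=\Delta(s)$, and $t\le_\xi s$ for every index $\xi$ which exceeds the tags of all entries of $y\setminus y(s)$.
\begin{itemize}
\item[(S1)] If $t\le_\xi s$, then $t\le_\eta s$ for all indices $\eta\ge\xi$, $y(t)\supseteq y(s)$, and all entries of $y(t)\setminus y(s)$ have tags below $\xi$.
\item[(S2)] Every $\le_\xi$-descending $\omega$-sequence has a $\le_\xi$-lower bound whose position and staircase are the unions of those in the sequence.
\item[(S3)] Each state $s$ admits every position $y\supseteq y(s)$ such that no entry of $y\setminus y(s)$ is under $\Delta(s)$.
\end{itemize}
\end{definition}

The states may carry information which their positions do not show. This is why the orders $\le_\xi$ are part of the structure.

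\begin{definition}\label{free}
We define the following three notions for boxes $K=(W,\gamma)$. The recursion is on $\gamma$ and, for fixed $\gamma$, on the order type of $W$.

(a) $\F(K)$ is the least normal filter on $\gamma$, possibly improper, which contains the clubs and the set of inaccessibles and satisfies the following.
\begin{itemize}
\item[(F1)] $\F(K^\xi)\subseteq\F(K)$ for all $\xi\in W$.
\item[(F2)] If $A\in\F(K)$, then $\{b\mid A\cap b\in\F(K_b)\}\in\F(K)$.
\item[(F3)] If $\xi\in W$ and $D$ is unavoidable from $y$ on $K^\xi$, then
\[
\{b\mid D\text{ is unavoidable from }y\text{ on }(K^\xi)_b\}\in\F(K).
\]
\end{itemize}
Ordinals $b$ for which the expressions in (F2) and (F3) are undefined are left out of these sets.

(b) Let $\Sbb$ be a system on $K$, $s$ a state, and $(J,a)$ a request in $y(s)$. We say $s$ \emph{accepts} $(J,a)$ if
\[
\{b\mid s\text{ admits }y(s)+(J,a,b)\}\in\F(J).
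\]
If the request has tag $\xi$, then $s$ is \emph{ready} for it if every $t\le_\xi s$ accepts it. The system is \emph{free} if the following hold for every state $s$.
\begin{itemize}
\item[(S4)] $s$ accepts every request $(J,0)$ in $y(s)$.
\item[(S5)] For every request in $y(s)$ with a tag $\xi$, the set
\[
\{y(t)\on K^\xi\mid t\le_\xi s\text{ and }t\text{ is ready for the request}\}
\]
is unavoidable from $y(s)\on K^\xi$ on $K^\xi$.
\end{itemize}

(c) Let $y$ be a position on $K$. A set $D$ is \emph{unavoidable from $y$ on $K$} if, in every free system on $K$, every state with position $y$ reaches a member of $D$.
\end{definition}

None of these notions depends on the choice of the sequences $\langle W_b\rangle$, since the filters contain the clubs. By (F1), if $J\cap K$ has the same height as $J$ then $\F(J\cap K)\subseteq\F(J)$.

Any set containing $y$ is unavoidable from $y$. So a system is free if all its states accept all requests. An example is the \emph{trivial system}. Its states are the positions themselves, its staircases are empty, and $y'\le_\xi y$ means that $y'\supseteq y$ and the new entries have tags below $\xi$.

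\section{Properties of free systems.}\label{operations}

\begin{lemma}\label{small}
If $\Sbb$ is free on $K=(W,\gamma)$, then each state belongs to a free subsystem of size at most $\gamma$. Hence unavoidability on $K$ can be tested using systems of size at most $\gamma$.
\end{lemma}

\begin{proof}
Take $M\prec H_\chi$ of size $\gamma$, closed under sequences of length less than $\gamma$, with $W\cup\gamma\subseteq M$, and containing $\Sbb$, $K$ and the given state. All positions and requests on $K$ belong to $M$.

By elementarity $\Sbb\cap M$ satisfies (S1) and (S2), and a state in $M$ admits the same positions in $\Sbb\cap M$ as in $\Sbb$. This gives (S3) and (S4). It also shows that a state in $M$ which is ready in $\Sbb$ is ready in $\Sbb\cap M$. For $s\in M$, each member of the set in (S5) for $\Sbb$ has a witness in $M$. So (S5) holds too.
\end{proof}

\begin{lemma}\label{proper}
The filter $\F(L^\alpha)$ is proper for every $\alpha<\kappa^+$.
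\end{lemma}

\begin{proof}
Let $U$ be a normal measure on $\kappa$ and $j:V\to M$ its ultrapower. The function $b\mapsto(L^\alpha)_b$ represents $L'=(j[\alpha],\kappa)$, which is a box of $M$.

The notions of Definition \ref{free} for a box $(W,\gamma)$ depend only on the isomorphism type of $(W,<,\gamma,\langle e_\xi\on\gamma\mid\xi\in W\rangle)$. The map $j\on\alpha$ is an isomorphism in this sense from $L^\alpha$ to $L'$. The models $V$ and $M$ have the same subsets of $\kappa$. By Lemma \ref{small} and induction along the recursion, the notions for $L^\alpha$ and its sub-boxes in $V$ therefore correspond exactly to those for $L'$ and its sub-boxes in $M$. A position $y$ on $L^\alpha$ has size less than $\kappa$, so its copy on $L'$ is $j(y)$.

We show $\F(L^\alpha)\subseteq U$ by induction on $\alpha$. It is enough to see that the normal filter $\F(L^\alpha)\cap U$ satisfies (F1)--(F3). Clause (F1) is the induction hypothesis. If $A\in\F(L^\alpha)$, then in $M$ we have $j(A)\cap\kappa=A\in\F(L')$, so the set in (F2) is in $U$. If $D$ is unavoidable from $y$ on $L^\xi$, then in $M$ the set $j(D)$ is unavoidable from $j(y)$ on $(j[\xi],\kappa)$. So the set in (F3) is in $U$.
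\end{proof}

We need three ways of making new systems from old.

\begin{definition}
Let $K=(W,\gamma)\subseteq L$ be boxes.

(1) Let $\Sbb$ be a system on $L$, let $s_0$ be a state with $K$ open in $y(s_0)$, and let $\zeta$ be an index of $L$ exceeding all members of $W$. The \emph{$\zeta$-shadow} of $\Sbb$ on $K$ below $s_0$ has as states all $s\le_\zeta s_0$. The position of $s$ is $y(s)\on K$, and its staircase is $\langle\Delta(s)_h\cap W\mid h<\gamma\rangle$. The orders $\le_\xi$ for $\xi\in W$ are those of $\Sbb$, and $\le_\zeta$ serves as $\le_\infty$.

(2) Let $\Tbb$ be a system on $K$. Its \emph{widening} to $L$ has as states the pairs $(u,y)$, where $u\in\Tbb$, $y$ is a position on $L$ in which $K$ is open, and $y\on K=y(u)$. The position of $(u,y)$ is $y$. Its staircase is $\Delta(u)$, continued with the constant value $\bigcup_{h<\gamma}\Delta(u)_h$. We put $(u',y')\le_\xi(u,y)$ if $y'\le_\xi y$ in the trivial system and $u'\le_{\xi^*}u$, where $\xi^*$ is the least index of $K$ which is at least $\xi$.

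(3) The \emph{product} of countably many systems on $L$ has as states the tuples of states which have a common position. The orders are coordinatewise, and the staircase of a tuple is the union of the staircases of its coordinates. The empty product is the trivial system.
\end{definition}

\begin{lemma}\label{ops}
Shadows, widenings and countable products of free systems are free. Moreover, every state of the widening of a free system on $(W,\gamma)$ accepts every request whose tag is not in $W$.
\end{lemma}

\begin{proof}
In each case (S1)--(S3) are inherited. For (S3) in a shadow, apply (S3) in $\Sbb$ to the union of $y(s)$ and the given position on $K$.

We prove (S4) and (S5) for the three constructions together, by induction on the order type of the set of tags of $L$. Thus the lemma may be used with $L^\xi$ in place of $L$ whenever $\xi$ is a tag of $L$.

\emph{Shadows.} A request in $y(s)\on K$ is also a request in $y(s)$. If $s$ accepts it, or is ready for it, in $\Sbb$, then the same is true in the shadow. This gives (S4).

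For (S5), let the request have tag $\xi$. Let $\Tbb$ be free on $K^\xi$, and let $u\in\Tbb$ have position $y(s)\on K^\xi$. The widening of $\Tbb$ to $L^\xi$ is free by induction, and $(u,y(s)\on L^\xi)$ is one of its states. By (S5) for $\Sbb$, this state reaches $y(t)\on L^\xi$ for some ready $t\le_\xi s$. So $u$ reaches $y(t)\on K^\xi$, as required.

\emph{Widenings.} Let $(J,a)$ be a request in $y$, where $(u,y)$ is a state and $J$ has height $c$. If $c>\gamma$, then moves at heights $b>\gamma$ do not change $y\on K$, so the request is accepted.

Suppose $c\le\gamma$, and that either $a=0$ or the tag of the request is not in $W$. Then $J\cap K$ is open in $y(u)$. For all inaccessible $b$ in a club,
\[
(y+(J,a,b))\on K=y(u)+(J\cap K,0,b).
\]
Since $\F(J\cap K)\subseteq\F(J)$, the request is accepted by (S4) for $\Tbb$. This proves (S4) and the last sentence of the lemma. In the cases considered so far every state is ready, so (S5) holds for them.

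There remains the case that $c\le\gamma$ and the request has tag $\xi\in W$. Then $J\subseteq K$, and $(J,a)$ is a request in $y(u)$. Let $\Sbb$ be free on $L^\xi$, and let $s\in\Sbb$ have position $y\on L^\xi$. The $\infty$-shadow of $\Sbb$ on $K^\xi$ below $s$ is free by induction. By (S5) for $\Tbb$ there are $s'\le s$ and a ready $u'\le_\xi u$ with $y(s')\on K^\xi=y(u')\on K^\xi$. Then $(u',y\cup y(s'))\le_\xi(u,y)$ is ready, and its position restricts to $y(s')$ on $L^\xi$.

\emph{Products.} The filters are countably complete, so a tuple accepts a request whenever all its coordinates do. This gives (S4), and shows that a tuple is ready if all its coordinates are.

For (S5), fix a state $\langle s_n\rangle$ of the product of the $\Sbb_n$, a request with tag $\xi$, a free system $\Tbb$ on $L^\xi$, and a state $u\in\Tbb$ whose position is the restriction to $L^\xi$ of that of $\langle s_n\rangle$. We extend $\langle s_n\rangle$ and $u$ in $\omega$ steps, keeping their positions equal on $L^\xi$.

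At step $n$, form the product of $\Tbb$ with the $\xi$-shadows on $L^\xi$ of the $\Sbb_m$, for $m\ne n$, below their current states. The shadows are free by the first part of the proof, and so the product is free by induction. Apply (S5) for $\Sbb_n$ to this product. We obtain $\le_\xi$-extensions of all coordinates, and a matching extension of $u$, such that the $n$th coordinate is ready. No position changes outside $L^\xi$, so the coordinates still have a common position.

Finally take lower bounds by (S2). Readiness is preserved by $\le_\xi$-extension, so every coordinate of the resulting tuple is ready.
\end{proof}

\section{Definition of the main forcing.}\label{main}

\begin{definition}
A \emph{thread} on $L^\beta$ is a pair $(\Sbb,s)$, where $\Sbb\in H_{\kappa^+}$ is a free system on $L^\beta$ and $s$ is a state of $\Sbb$. The thread $(\Sbb,t)$ \emph{extends} $(\Sbb,s)$ if $t\le s$.

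For $\alpha<\kappa^+$, $\Pbb_\alpha$ is the set of pairs $p=(y^p,\Sigma^p)$ such that
\begin{itemize}
\item $y^p$ is a position on $L^\alpha$;
\item $\Sigma^p$ is a countable set of threads, each on some $L^\beta$ with $\beta\le\alpha$;
\item if $(\Sbb,s)\in\Sigma^p$ is on $L^\beta$, then $y(s)=y^p\on L^\beta$.
\end{itemize}
Let $\Pbb=\bigcup_{\alpha<\kappa^+}\Pbb_\alpha$. We put $q\le p$ if $y^q\supseteq y^p$ and every thread of $p$ is extended by some thread of $q$.
\end{definition}

By Lemma \ref{small}, any state of any free system on a top box can be made into a thread, after passing to an isomorphic copy of a subsystem. We do this without further comment.

For $p\in\Pbb_\alpha$, let $\Sbb^\alpha_p$ be the product of the widenings to $L^\alpha$ of the systems in the threads of $p$, with one factor for each thread. It is free. Let $s_p$ be its state determined by $p$.

The following facts are immediate from the definitions.
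\begin{itemize}
\item[(P1)] If $s_p$ reaches $y$, then $p$ has an extension in $\Pbb_\alpha$ with position $y$.
\item[(P2)] If $p\in\Pbb_\alpha$ and $y^q\on L^\alpha=y^p$, then $(y^q,\Sigma^p\cup\Sigma^q)$ extends $p$ and $q$.
\item[(P3)] If $p\in\Pbb_\alpha$ and $q\le p$, then $q\on\alpha\le p$. Here $q\on\alpha\in\Pbb_\alpha$ consists of $y^q\on L^\alpha$ and those threads of $q$ which are on some $L^\beta$ with $\beta\le\alpha$.
\end{itemize}

\begin{lemma}\label{closed}
$\Pbb$ and each $\Pbb_\alpha$ are countably closed.
\end{lemma}

\begin{proof}
Let $\langle p_n\mid n<\omega\rangle$ be descending. For each $n$ and each thread of $p_n$, choose successive extensions of it in $p_{n+1},p_{n+2},\dots$, and take a lower bound as in (S2). These countably many threads, together with $\bigcup_ny^{p_n}$, form a lower bound.
\end{proof}

The next lemma is the reason for allowing all free systems in conditions.

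\begin{lemma}\label{antichain}
Let $\A\subseteq\Pbb_\alpha$ be a maximal antichain of $\Pbb$. Then every $p\in\Pbb_\alpha$ has an extension in $\Pbb_\alpha$ which lies below a member of $\A$. Moreover, the set
\[
D_{\A}=\{y^q\mid q\in\Pbb_\alpha\text{ and }q\text{ lies below a member of }\A\}
\]
is unavoidable on $L^\alpha$ from every position.
\end{lemma}

\begin{proof}
The first assertion follows from (P3). For the second, let $u$ be a state of a free system on $L^\alpha$. Apply the first assertion to the condition with position $y(u)$ whose only thread is given by $u$.
\end{proof}

\section{Preservation of $\kappa^+$ and greater cardinals.}\label{cc}

\begin{proposition}\label{chain}
$\Pbb$ has size $\kappa^+$ and has the $\kappa^+$-chain condition. It preserves $\omega_1$, and forces that every ordinal below $\kappa$ has size at most $\aleph_1$.
\end{proposition}

\begin{proof}
We have $\Pbb\subseteq H_{\kappa^+}$ and $2^\kappa=\kappa^+$. By Lemma \ref{closed}, $\omega_1$ is preserved.

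Let $p_i$, for $i<\kappa^+$, be conditions. We may assume there is $\beta<\kappa$ such that all entries of all the $y^{p_i}$ have height less than $\beta$. Let $X_i$ consist of the tags of entries of $y^{p_i}$, together with $\Delta(s_{p_i})_\beta$. Then $|X_i|<\kappa$. By the $\Delta$-system lemma and counting, there are $i\ne j$ such that $y^{p_i}$ and $y^{p_j}$ have the same restriction to $(X_i\cap X_j)\times\beta$.

So $y=y^{p_i}\cup y^{p_j}$ is a position. The entries of $y\setminus y^{p_i}$ have tags outside $X_i$, and so are not under $\Delta(s_{p_i})$. The same holds for $j$. Take $\alpha$ with $p_i,p_j\in\Pbb_\alpha$. By (S3) and (P1), both conditions have extensions with position $y$. By (P2) they are compatible.

An entry of successor height is never under a staircase. So any condition can be extended by giving any value less than $h$ to an unused pair $(0,h)$ with $h$ a successor. By density, for each $\beta<\kappa$ the generic values at $(0,\beta+i+1)$, for $i<\omega_1$, include every ordinal below $\beta$.
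\end{proof}

\section{Preservation of $\kappa$.}\label{kappa}

\begin{proposition}\label{regular}
Forcing with $\Pbb$ preserves the regularity of $\kappa$.
\end{proposition}

The proof takes up this section. Let $p_0\in\Pbb$, let $\theta<\kappa$, and let $\A_i$, for $i<\theta$, be maximal antichains. It is enough to find $p\le p_0$ and a set of size less than $\kappa$ whose intersection with each $\A_i$ is predense below $p$. By the chain condition there is $\alpha<\kappa^+$ with $p_0\in\Pbb_\alpha$ and $\A_i\subseteq\Pbb_\alpha$ for all $i$. Write $L=L^\alpha$.

Choose $N\prec H_\chi$ of size $\kappa$ which is closed under sequences of length less than $\kappa$ and contains all the objects fixed so far. Enumerate $N$ in order type $\kappa$, and let $N_h$ be the set of its first $h$ elements. Thus $N_\kappa=N$.

\begin{definition}
An inaccessible $c<\kappa$ is a \emph{model height} if $N_c\prec N$, $N_c\cap\kappa=c$, $N_c$ is closed under sequences of length less than $c$, and $N_c$ contains the objects fixed before $N$ was chosen.

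For $\zeta\le\alpha+1$, a model height $c$ is \emph{$\zeta$-good} if $\zeta\in N_c$ and $c$ belongs to every set in $N_c\cap\F(L^\zeta)$.
\end{definition}

If $c$ is a model height and $\zeta\in N_c$, then $(L^\zeta)_c=(N_c\cap\zeta,c)$. The positions on this box are exactly the positions on $L^\zeta$ which belong to $N_c$.

\begin{lemma}\label{good}
The $\zeta$-good heights form a set in $\F(L^\zeta)$. If $c$ is $\zeta$-good, $\eta\in N_c$ and $\eta\le\zeta$, then the $\eta$-good heights below $c$ form a set in $\F((L^\eta)_c)$.
\end{lemma}

\begin{proof}
If $c$ is $\kappa$ or a model height, then all inaccessibles in some club of $c$ are model heights. The first assertion now follows by normality.

For the second, let $A\in N_c\cap\F(L^\eta)$. The set $\{b\mid A\cap b\in\F((L^\eta)_b)\}$ belongs to $N_c$. It belongs to $\F(L^\zeta)$ by (F2) and (F1), and so it contains $c$. Thus $A\cap c\in\F((L^\eta)_c)$ for every such $A$. Now use the normality of $\F((L^\eta)_c)$.
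\end{proof}

Define a staircase $\Delta^*$ on $L$ by
\[
\Delta^*_h=\bigcup\{\Delta_h\mid\Delta\in N_h\text{ is a staircase on }L\}.
\]
If $c$ is a model height and $\Delta\in N_c$ is a staircase on $L$, then
\begin{equation}\label{stairs}
\Delta_h\subseteq N_c\text{ for }h\le c,\qquad\Delta_h\subseteq\Delta^*_h\text{ for }h\ge c.
\end{equation}
The first inclusion holds for $h<c$ because $\Delta_h\in N_c$ has size less than $c$, and for $h=c$ by continuity. It follows that $\Delta^*_c=N_c\cap\alpha$.

By Lemmas \ref{proper} and \ref{good}, fix an $(\alpha+1)$-good height $\gamma$. It is also $\alpha$-good. We now define a system which ensures that whatever is added under $\Delta^*$ above $\gamma$ is added at good heights.

\begin{definition}
A height $c\ge\gamma$ is \emph{used} in a position $y$ on $L$ if some entry of height $c$ is under $\Delta^*$.

The states of $\Mbb$ are the positions $y$ on $L$ with the following property. For each used height $c$ there is a request $(L^\zeta,a)$, with $\zeta\le\alpha$ and $a<c$, such that $c$ is $\zeta$-good and the part of $y$ under $\Delta^*$ at height $c$ is $\emptyset+(L^\zeta,a,c)$. We also require that $\gamma$ is used, with the request $(L,0)$.

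The position of a state is itself, and its staircase is $\Delta^*$. We put $y'\le_\xi y$ if this holds in the trivial system and no new entry under $\Delta^*$ has a height used in $y$.
\end{definition}

\begin{lemma}\label{M}
$\Mbb$ is a free system on $L$.
\end{lemma}

\begin{proof}
Clauses (S1)--(S3) are clear. We show that each state $y$ accepts each request $(J,a)$ in $y$. Let $J=(Z,c)$. If $c\le\gamma$, the new height is below $\gamma$ and there is nothing to check. If $c=\kappa$, then $J=L^\zeta$ for some $\zeta$, and all sufficiently large $\zeta$-good heights can be used.

Suppose $\gamma<c<\kappa$. If $Z\cap\Delta^*_c=\emptyset$, then no new entry is under $\Delta^*$. Otherwise $c$ is used in $y$, say with a request $(L^\zeta,a')$. Then $c$ is $\zeta$-good and $Z\cap\Delta^*_c=Z\cap N_c\subseteq\zeta$.

The boxes $J$ and $L_c$ have the same height, so $Z\cap N_c$ is an initial segment of both $Z$ and $N_c\cap\alpha$. Let $\eta$ be the least ordinal in $N_c$ exceeding all its members. Then $\eta\le\zeta$ and $J\cap L_c=(L^\eta)_c$. By Lemma \ref{good} and (F1), the set of $b<c$ such that $b$ is $\eta$-good and $Z_b\cap\Delta^*_b=N_b\cap\eta$ is in $\F(J)$.

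For all sufficiently large such $b$, the part of $y+(J,a,b)$ under $\Delta^*$ at height $b$ has the required form. It is $\emptyset+(L^\eta,a,b)$ if the request has a tag in $N_c$, for then $\eta$ is the successor of that tag. Otherwise it is $\emptyset+(L^\eta,0,b)$.
\end{proof}

The main step is the following amalgamation.

\begin{lemma}\label{amalgam}
Let $\Tbb$ be a free system on $L$ such that $t\mapsto y(t)$ is an order preserving map from $\Tbb$ into $\Mbb$. Let $\Sbb\in N_\gamma$ be a free system on $L$. If $t\in\Tbb$, $s\in\Sbb\cap N_\gamma$ and $y(s)=y(t)\on L_\gamma$, then $s$ and $t$ reach a common position.
\end{lemma}

\begin{proof}
We construct descending sequences of states $s_i\in\Sbb$ and $t_i\in\Tbb$, and a strictly increasing sequence of ordinals $c_i$. Each $c_i$ is either a height used in $y(t_i)$ or is $\kappa$. Writing $L_\kappa=L$, we maintain
\[
s_i\in N_{c_i}\quad\text{and}\quad y(s_i)=y(t_i)\on L_{c_i}.
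\]
Start with $s_0=s$, $t_0=t$ and $c_0=\gamma$. If $c_i=\kappa$ for some $i$, we stop and the lemma is proved.

\emph{Successor steps.} Let $c=c_i$ be used in $y(t_i)$ with the request $(L^\zeta,a)$, so that $c$ is $\zeta$-good. We first find $s'\le s_i$ in $N_c$ and $t'\le t_i$ such that $y(s')=y(t')\on L_c$ and $s'$ accepts $(L^\zeta,a)$. If $a=0$, take $s'=s_i$ and $t'=t_i$, using (S4).

If $a\ne0$, then $\zeta=\xi+1$ for some $\xi$. By (S5) the set
\[
D=\{y(u)\on L^\xi\mid u\le_\xi s_i\text{ and }u\text{ is ready for }(L^\zeta,a)\}
\]
is unavoidable from $y(s_i)\on L^\xi$ on $L^\xi$. It belongs to $N_c$. By (F3) and goodness, $D$ is unavoidable from the same position on $K=(L^\xi)_c$. The box $K$ is open in $y(t_i)$, and the $\xi$-shadow of $\Tbb$ on $K$ below $t_i$ is free. So there is $t'\le_\xi t_i$ with $y(t')\on K\in D$.

This position belongs to $N_c$. By elementarity there is a ready $s'\le_\xi s_i$ in $N_c$ with $y(s')\on L^\xi=y(t')\on K$. Neither position has changed at tags from $\xi$ upwards, so $y(s')=y(t')\on L_c$.

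In either case, the set of $b$ such that $s'$ admits $y(s')+(L^\zeta,a,b)$ belongs to $N_c\cap\F(L^\zeta)$, and so contains $c$. Let $t_{i+1}=t'$. Let $c_{i+1}$ be the least height above $c$ used in $y(t')$, or $\kappa$ if there is none. By elementarity choose $s^+\le s'$ in $N_{c_{i+1}}$ with $\Delta(s^+)=\Delta(s')$ and
\[
y(s^+)=y(s')+(L^\zeta,a,c).
\]
This position is the restriction of $y(t')$ to $(N_c\cap\alpha)\times(c+1)$.

Apply (\ref{stairs}) to $\Delta(s')\in N_c$. An entry of $y(t')$ under $\Delta(s')$ of height at most $c$ is already in $y(s^+)$. There is no such entry of height strictly between $c$ and $c_{i+1}$, since its height would be used. So by (S3), $s^+$ admits $y(t')\on L_{c_{i+1}}$. Choose a witness $s_{i+1}\in N_{c_{i+1}}$.

\emph{Limit steps.} Let $i$ be a countable limit ordinal and $d=\sup_{j<i}c_j$. Apply (S2) to a cofinal $\omega$-subsequence to get $t_i$ with $y(t_i)=\bigcup_{j<i}y(t_j)$. Since $d$ is singular, it is not used. Let $c_i$ be the least height above $d$ used in $y(t_i)$, or $\kappa$ if there is none.

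The model $N_{c_i}$ is closed under countable sequences. So it contains a lower bound $s^+$ of the $s_j$, obtained from a cofinal subsequence as in (S2). Then $y(s^+)$ consists of the entries of $y(t_i)$ which lie in some $L_{c_j}$ with $j<i$.

Consider an entry of $y(t_i)$ under $\Delta(s^+)$. It is under $\Delta(s_j)$ for some $j<i$. If its height is less than $d$, then by (\ref{stairs}) it lies in $L_{c_k}$ for all large $k<i$, and so is in $y(s^+)$. Otherwise its height is used, again by (\ref{stairs}), and so is at least $c_i$. Hence $s^+$ admits $y(t_i)\on L_{c_i}$. Choose a witness $s_i\in N_{c_i}$.

\emph{Termination.} Suppose the construction runs for $\omega_1$ steps. For each limit $i$, the height $c_i$ is already used in $y(t_j)$ for some $j<i$. By Fodor's lemma, a single $y(t_j)$ uses uncountably many heights. This is impossible.
\end{proof}

\begin{proof}[Proof of Proposition \ref{regular}]
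The state $s_{p_0}$ belongs to $N_\gamma$ and accepts $(L,0)$. Since $\gamma$ is $\alpha$-good, it admits $y_1=y^{p_0}+(L,0,\gamma)$. This position is a state of $\Mbb$. Let $p$ be an extension of $p_0$ with position $y_1$ which has $(\Mbb,y_1)$ among its threads. We show that each $\A_i\cap N_\gamma$ is predense below $p$.

Let $p'\le p$, with $p'\in\Pbb_\beta$ and $\beta\ge\alpha$. Let $\Tbb$ be the $\infty$-shadow of $\Sbb^\beta_{p'}$ on $L$ below $s_{p'}$. Since $p'$ has a thread in $\Mbb$, the system $\Tbb$ is as in Lemma \ref{amalgam}.

By Lemma \ref{antichain}, $D_{\A_i}$ is unavoidable on $L$ from every position. It belongs to $N_\gamma$, as does every position on $L_\gamma$. By (F3) and the $(\alpha+1)$-goodness of $\gamma$, it is unavoidable on $L_\gamma$ from every position on $L_\gamma$. The $\infty$-shadow of $\Tbb$ on $L_\gamma$ is free, so there is $t\in\Tbb$ with $y(t)\on L_\gamma\in D_{\A_i}$.

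By elementarity there is $q\in\Pbb_\alpha\cap N_\gamma$ which lies below a member of $\A_i\cap N_\gamma$ and has $y^q=y(t)\on L_\gamma$. Lemma \ref{amalgam}, applied to $\Sbb^\alpha_q$, shows that $s_q$ and $t$ reach a common position on $L$. By (P1) and (P2), $q$ and $p'$ are compatible.
\end{proof}

\section{Showing $\Pbb$ forces $\Ev(\omega_2)$.}\label{evade}

It remains to see that the promises we began with are free systems.

Fix a tag $\xi$ and a name $\dot\Phi$ for an operator on $\kappa$. Suppose that for each finite $x\subseteq\kappa$ there is a maximal antichain of $\Pbb$, contained in $\Pbb_\xi$, whose members decide $\dot\Phi(x)$. For a position $y$, let $O(y)$ be the countable set of labels and heights of its points with tag $\xi$.

\begin{definition}
The system $\Ebb=\Ebb(\xi,\dot\Phi)$ on $L^{\xi+1}$ is defined as follows. A state is a pair $s=(y,\vec\tau)$, where $y$ is a position on $L^{\xi+1}$ and $\vec\tau$ is a sequence of threads of countable length, such that
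\[
r_s=(y\on L^\xi,\rge(\vec\tau))\in\Pbb_\xi.
\]
Its position is $y$. Its staircase is the union of the staircases of its threads and the staircase with constant value $\{\xi\}$.

Let $s'=(y',\vec\tau')$. We put $s'\le s$ if
\begin{itemize}
\item $y'\supseteq y$;
\item $\vec\tau'$ is at least as long as $\vec\tau$, and each thread of $\vec\tau$ is extended by the thread in the same place in $\vec\tau'$;
\item the points of $y'\setminus y$ with tag $\xi$ can be well-ordered so that the following holds for each of them. If it has label $a$ and height $b$, then $r_{s'}\Vdash b\notin\dot\Phi(x)$ for every finite set $x$ drawn from $\{a\}$, $O(y)$, and the labels and heights of its predecessors.
\end{itemize}
We put $s'\le_\xi s$ if, in addition, all new entries have tags below $\xi$. For $\eta<\xi$, we put $s'\le_\eta s$ if the two sequences have the same length and the same systems, and $s'\le_\eta s$ in the product of the widenings of these systems to $L^{\xi+1}$.
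\end{definition}

\begin{lemma}\label{E}
$\Ebb$ is a free system.
\end{lemma}

\begin{proof}
If $s'\le s$, then $r_{s'}\le r_s$. Transitivity follows by concatenating well-orderings. So does (S2), on taking the union of the positions and a lower bound in each place of the sequences of threads. Clause (S1) is clear.

Given a state $s$, consider the product of the widenings of the systems in its sequence. This product is free, and an extension in it which adds no point with tag $\xi$ is also an extension in $\Ebb$. Hence (S3), (S4), and (S5) for requests with tag below $\xi$, are inherited from the product.

Let $(J,a)$ be a request with tag $\xi$ in the position $y$ of $s$. Suppose $r_s$ decides $\dot\Phi(x)$ for every finite $x\subseteq O(y)\cup\{a\}$. By Lemma \ref{ops} the product accepts the request. All but countably many $b$ lie outside the decided values, so $s$ accepts it in $\Ebb$. The same argument applies to every $\le_\xi$-extension of $s$. So $s$ is ready.

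Now let $s$ be arbitrary. Let $u$ be a state of a free system on $L^\xi$ with position $y\on L^\xi$. Add the thread given by $u$ to $r_s$. By Lemmas \ref{antichain} and \ref{closed}, the resulting condition has an extension $r\in\Pbb_\xi$ which decides $\dot\Phi(x)$ for all finite $x\subseteq O(y)\cup\{a\}$.

List the threads of $r$, with repetitions if necessary, in a sequence $\vec\tau'$ whose initial places extend those of the sequence of $s$. Then $(y\cup y^r,\vec\tau')\le_\xi s$ is ready, and $u$ reaches $y^r$. This proves (S5).
\end{proof}

\begin{proposition}\label{forcesEv}
$\Pbb$ forces that $\kappa=\omega_2$ and that $\Ev(\omega_2)$ holds.
\end{proposition}

\begin{proof}
That $\kappa=\omega_2$ follows from Propositions \ref{chain} and \ref{regular}.

Let $\dot\Phi_\nu$, for $\nu<\kappa$, be names for operators on $\kappa$. As $\Pbb$ is countably closed, for each $\nu$ and $x$ there is a maximal antichain of conditions deciding $\dot\Phi_\nu(x)$. By the chain condition there is a tag $\xi$ such that all these antichains are contained in $\Pbb_\xi$. Let $G$ be generic and $y^G=\bigcup_{p\in G}y^p$.

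Let $0<a<\kappa$ and $p\in\Pbb$. By (S5), applied to the trivial system, $s_p$ has an extension which accepts $(L^{\xi+1},a)$. The filter $\F(L^{\xi+1})$ is proper. So, by density, $y^G$ has a point with tag $\xi$ and label $a$. Let $g(a)$ be the least height of such a point, and let $g(0)=0$. Since $y^G$ is a function, $g$ is injective.

Fix $\nu$, and let $\Ebb=\Ebb(\xi,\dot\Phi_\nu)$. To any condition $p$ we can add a thread given by the state $(y^p\on L^{\xi+1},\emptyset)$ of $\Ebb$. So some $p\in G$ has a thread given by a state of $\Ebb$.

Any condition $q$ with a thread given by a state $s$ of $\Ebb$ forces $r_s$ into the generic filter. Indeed, each $q'\le q$ has a thread given by some $s'\le s$. By (P2), $q'$ is compatible with $r_{s'}$, and so with $r_s$.

Let $E=O(y^p)\cup\{0\}$, and let $F$ be a finite subset of $\kappa\setminus E$. Choose $q\le p$ in $G$ such that $y^q$ contains the points $(\xi,g(a))$ for $a\in F$. None of these points is in $y^p$. The thread of $p$ is extended in $q$ by a thread given by a state $s$, and $r_s\in G$. The well-ordering witnessing this extension enumerates $F$ as required in Definition \ref{ev}. So $g$ evades $\dot\Phi_\nu^G$.
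\end{proof}

\section{Adding isomorphisms between sets of reals.}\label{reals}

\begin{lemma}\label{transfer}
$\Ev(\omega_2)$ implies $(**)$ and $\Ev(\omega_1)$, and is preserved by ccc forcing.
\end{lemma}

\begin{proof}
For $(**)$, evade the operators $x\mapsto f[x]\cup f^{-1}[x]$, and apply the definition to sets with one or two elements.

Given operators on $\omega_1$, copy each of them to each $\delta\in[\omega_1,\omega_2)$ by a bijection depending only on $\delta$. Extend each copy $\Phi$ to $\omega_2$ by $x\mapsto\Phi(x\cap\delta)$. Let $g$ evade all these operators. Choose $\delta\ge\omega_1$ closed under $g$, and copy $g\on\delta$ back to $\omega_1$.

Finally, for any $\omega_2$-sequence of operators in a ccc extension there is such a sequence in the ground model whose values include theirs.
\end{proof}

\begin{proposition}\label{iso}
Suppose $2^{\aleph_0}\le\aleph_2$, $\lambda\in\{\omega_1,\omega_2\}$, and $\Ev(\lambda)$ holds. If $A$ and $B$ are $\lambda$-dense sets of reals, then a ccc forcing of size $\lambda$ makes them order isomorphic.
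\end{proposition}

\begin{proof}
Put $A_0=A$ and $A_1=B$. Enumerate without repetition, as $(u_\nu,\epsilon_\nu,I_\nu)$ for $\nu<\lambda$, the triples $(u,\epsilon,I)$ such that $\epsilon<2$, $u\in A_\epsilon$ and $I$ is a rational open interval. For each $\epsilon$ and $I$, enumerate $A_{1-\epsilon}\cap I$ without repetition as $z^{\epsilon,I}_\beta$ for $\beta<\lambda$.

\emph{The operators.} We regard a vector in $\Rbb^{2n}$ as a sequence of $n$ pairs. Let $X\subseteq\Rbb^{2n}$ be countable, $1\le k\le n$, $w\in\Rbb^{2k-1}$ and $\sigma\in\{+,-\}^{2k-1}$. Let $Q$ be an open rational cube in $\Rbb^{2n}$, by which we mean a product of rational intervals. Consider the vectors in $X\cap Q$ whose first $2k-1$ coordinates differ from those of $w$ with the signs $\sigma$. Let $C(X,w,\sigma,Q)$ be the set of reals $v$ such that $(w,v)$ is in the closure of the projection of these vectors to the first $2k$ coordinates.

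In any set of reals, only countably many points fail to be limits of the set from both sides. Let $\Psi_X(w)$ be the set of all such exceptional points of the sets $C(X',w,\sigma,Q)$. Here $\sigma$ and $Q$ vary, and $X'$ ranges over the images of $X$ under permutations of the $n$ pairs. Thus $\Psi_X(w)$ is countable.

For finite $x\subseteq\lambda$, let $\rho(x)$ be the countable set of all $u_\nu$ and all $z^{\epsilon,I}_\nu$ with $\nu\in x$. Let $\Phi_X(x)$ be the set of $\beta$ such that some $z^{\epsilon,I}_\beta$ lies in $\Psi_X(w)$ for some tuple $w$ from $\rho(x)$. This defines at most $\aleph_2$ operators. Fix an injection $g$ which evades them all.

\emph{The forcing.} Put $v_\nu=z^{\epsilon_\nu,I_\nu}_{g(\nu)}$. Let $\pi_\nu\in A\times B$ be $(u_\nu,v_\nu)$ if $\epsilon_\nu=0$, and $(v_\nu,u_\nu)$ if $\epsilon_\nu=1$. A condition is a finite set $F\subseteq\lambda$ such that the pairs $\pi_\nu$, for $\nu\in F$, are distinct and form a strictly increasing function. The order is reverse inclusion. By choosing $I$ inside the appropriate gap, any member of $A$ can be added to the domain, and any member of $B$ to the range. So the forcing adds an isomorphism.

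\emph{The chain condition.} Take uncountably many conditions. We may assume that they form a $\Delta$-system, each having $n\ge1$ elements outside the root. We may also assume that a fixed sequence of rational rectangles, strictly increasing in both coordinates, has one pair of each condition in each rectangle, and that $\epsilon_\nu$ depends only on the rectangle. Each real is a coordinate of only countably many $\pi_\nu$, since $g$ is injective. So we may assume that pairs outside the root from different conditions have no coordinate in common.

Represent each condition by the vector $(u_1,v_1,\dots,u_n,v_n)$ which lists $(u_\nu,v_\nu)$ for its elements outside the root, in the order of the rectangles. Two conditions are compatible if, for each $k$, their differences at $u_k$ and at $v_k$ have the same sign.

Let $X$ be a countable dense subset of this set of vectors. Choose one of the vectors, $\vec x\notin X$, coming from elements $\nu$ outside the countable exceptional set for $\Phi_X$. After permuting the pairs in all the vectors, we have for its coordinates
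\[
v_k\notin\Psi_X(u_1,v_1,\dots,u_{k-1},v_{k-1},u_k)\qquad(1\le k\le n).
\]
Let $X_k$ be the set of vectors in $X$ which satisfy the sign requirement with $\vec x$ in the first $k$ pairs. We show by induction that $\vec x$ is in the closure of $X_k$. For $k=0$ this is density.

Suppose it holds for $k-1$, and let $w=(u_1,v_1,\dots,u_k)$. There is $\sigma$ such that $\vec x$ is in the closure of the nonempty set of vectors in $X_{k-1}$ which differ from $w$ with the signs $\sigma$. Let $Q$ be any rational cube containing $\vec x$. Then $v_k\in C(X,w,\sigma,Q)$. Since $v_k\notin\Psi_X(w)$, this set has a member on the side of $v_k$ given by the last sign of $\sigma$. So some vector in $X\cap Q$ has the signs $\sigma$ and has its next coordinate on that side of $v_k$. This vector is in $X_k$.

In particular $X_n\ne\emptyset$, so two of the conditions are compatible.
\end{proof}

\section{Summary of results proven}\label{summary}

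\begin{theorem}\label{thm1}
Suppose $\kappa$ is measurable and $2^\kappa=\kappa^+$. There is a countably closed forcing with the $\kappa^+$-chain condition which makes $\kappa$ into $\omega_2$ and forces CH, $2^{\aleph_2}=\aleph_3$ and $\Ev(\omega_2)$. In particular, it forces the principle $(**)$ of Moore and Todorcevic.
\end{theorem}

\begin{proof}
Use Lemma \ref{closed}, Propositions \ref{chain}, \ref{regular} and \ref{forcesEv}, and Lemma \ref{transfer}. CH holds because no reals are added and all cardinals between $\omega_1$ and $\kappa$ are collapsed. Counting names gives $2^\kappa=\kappa^+$.
\end{proof}

\begin{theorem}\label{thm2}
If there is a measurable cardinal, then there is a forcing extension in which Martin's axiom holds, $2^{\aleph_0}=\aleph_3$, and for every infinite $\lambda<2^{\aleph_0}$ any two $\lambda$-dense sets of reals are order isomorphic. In particular, it is consistent that all $\aleph_2$-dense sets of reals are isomorphic and that such sets exist.
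\end{theorem}

\begin{proof}
Let $\kappa$ be measurable. Collapsing $2^\kappa$ to $\kappa^+$ by $\kappa^+$-closed forcing preserves this, so we may pass to the model of Theorem \ref{thm1}.

There, perform a finite support iteration of length $\omega_3$ of ccc forcings of size at most $\aleph_2$. Since $\aleph_2^{\aleph_0}=\aleph_2$, each intermediate model satisfies $2^{\aleph_0}\le\aleph_2$. By Lemma \ref{transfer} it also satisfies $\Ev(\omega_1)$ and $\Ev(\omega_2)$. So Proposition \ref{iso} applies at every stage.

Every pair of sets of at most $\aleph_2$ reals in the final model appears at an intermediate stage. Since $\aleph_3^{\aleph_2}=\aleph_3$, the usual bookkeeping deals with all pairs of $\aleph_1$-dense sets, all pairs of $\aleph_2$-dense sets, and all instances of Martin's axiom for $\aleph_2$ dense sets. The case $\lambda=\aleph_0$ is Cantor's theorem.
\end{proof}

\begin{remark}
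Measurability was used, beyond inaccessibility, only in Lemma \ref{proper}, and we have not tried to find the weakest hypothesis which makes the filters proper. Our argument does not treat $\aleph_3$-dense sets. An extension of it to that case would presumably need boxes of two different sizes.
\end{remark}

\end{document}
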